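\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\z}{\zeta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bt}{\mathbf t}
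\newcommand{\bn}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Concentration along shortest loops]{Concentration along shortest loops and the sharp exponent for the Lane--Emden problem in non-simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge8$, be a smooth bounded domain which is not simply connected. We prove that $\Delta u+u^p=0$ has infinitely many positive solutions vanishing on $\pa\Omega$, for every $p$ in an interval $(\frac{n+1}{n-3}-\e_n,\frac{n+1}{n-3})$ that does not depend on $\Omega$. The upper endpoint is optimal by Passaseo's example. In high dimensions the same holds for all but an arbitrarily small fraction of the exponents between $\frac{n+2}{n-2}$ and $\frac{n+1}{n-3}$. No symmetry, curvature or non-degeneracy is assumed. The solutions concentrate along a shortest non-contractible loop of $\overline\Omega$.
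\end{abstract}
\maketitle

\section{Introduction and statement of main results}

We study the Lane--Emden--Fowler problem
\begin{equation}\label{P}
\Delta u+u^p=0,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\pa\Omega,
\end{equation}
in a smooth bounded domain $\Omega\subset\R^n$. Write $p_k=\frac{n-k+2}{n-k-2}$. For $1<p<p_0$ there is always a solution. For $p\ge p_0$ there is none in a star-shaped domain \cite{Po} and there is one in an annulus \cite{KW}. Bahri and Coron \cite{BC} proved that nontrivial homology gives a solution at $p=p_0$, and Rabinowitz asked whether topology also suffices for $p>p_0$, see \cite{Br}. Passaseo \cite{Pa} showed that a solid torus in $\R^n$, $n\ge4$, can have no solution for $p\ge p_1=\frac{n+1}{n-3}$. This leaves the question whether a non-contractible loop produces solutions in the range $p_0<p<p_1$, and whether $p_1$ is the true threshold.

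Existence for supercritical $p$ is known in symmetric domains (see \cite{CP,WY}), in domains with small holes \cite{DFM,DW} and in thin tubes \cite{PPS}. The closest result to ours is that of del Pino, Musso and Pacard \cite{DMP}. They assume that $n\ge8$ and that $\pa\Omega$ contains a non-degenerate closed geodesic with negative normal curvature. They find solutions concentrating on it as $p\uparrow p_1$, away from resonant values of $p$. Deng, Mahmoudi and Musso \cite{DMM} extended this to non-degenerate $k$-dimensional minimal submanifolds of $\pa\Omega$, under a curvature condition and along a sequence $p\uparrow p_k$. In these theorems the hypotheses are geometric, and the exponents depend on the domain.

We show that topology alone is enough.

\begin{theorem}\label{T1}
For every $n\ge8$ there is $\e_n>0$ such that, if $p_1-\e_n<p<p_1$, then Problem \eqref{P} has infinitely many solutions in every smooth bounded domain of $\R^n$ which is not simply connected.
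\end{theorem}

Thus $p_1$ is exactly the supremum of the exponents for which \eqref{P} is solvable in all non-simply connected domains. In high dimensions we reach most of the interval $(p_0,p_1)$.

\begin{theorem}\label{T2}
For every $\eta>0$ there is $n_\eta$ such that the conclusion of Theorem \ref{T1} holds whenever $n\ge n_\eta$ and
$$p_0+\eta(p_1-p_0)\le p\le p_1-\eta(p_1-p_0).$$
\end{theorem}

We do not treat $n\le7$, the remaining exponents, or simply connected domains.

\medskip
The profile of our solutions is periodic along the curve. Put
$$N=n-1,\qquad a=\frac2{p-1},\qquad \s=2a+2-N,$$
so that $p_0<p<p_1$ means $1>\s>0$. A \emph{string} is a positive solution $W(x,t)$ of $\Delta W+W^p=0$ in $\R^N\times\R$ which is radial in $x$, even and $1$-periodic in $t$, and satisfies $W\le C(1+|x|)^{2-N}$ and $W_t<0$ for $0<t<\frac12$. Let $L=-\Delta-pW^{p-1}$ and $\cC=\R^N\times(-\frac12,\frac12)$. A \emph{$\ka$-wave} is a solution of $L\Psi=0$, radial in $x$, with $\Psi(x,t+1)=e^{i\ka}\Psi(x,t)$, $\na\Psi\in L^2(\cC)$ and $\Psi\to0$ as $|x|\to\infty$. We call $W$ \emph{admissible} if:
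\begin{itemize}
\item[(i)] every $0$-wave is a multiple of $W_t$;
\item[(ii)] exactly one $\theta\in(0,\pi]$ carries a nonzero wave $\Psi$; moreover $\theta<\pi$, $\Psi$ is unique up to a factor, and its flux $\mathsf f=\operatorname{Im}\int_{\R^N}\bar\Psi\Psi_t\,dx$, which is independent of $t$, is not zero.
\end{itemize}
Theorems \ref{T1} and \ref{T2} follow from the next two statements.

\begin{theorem}\label{T3}
Let $n\ge8$, $p_0<p<p_1$, and let $W$ be an admissible string. Let $\Omega$ be smooth, bounded and not simply connected, and let $l_\Omega$ be the least length of a non-contractible loop in $\overline\Omega$. Then there are such a loop $\G_*$ of length $l_\Omega$, integers $j\to\infty$, and solutions $u_j$ of \eqref{P} with
$$(l_\Omega/j)^{\s}\,|\na u_j|^2\rightharpoonup\Big(\int_{\cC}|\na W|^2\Big)\,\delta_{\G_*},$$
where $\delta_{\G_*}$ is the length measure on $\G_*$.
\end{theorem}

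\begin{proposition}\label{Pstr}
Admissible strings exist for the exponents in Theorems \ref{T1} and \ref{T2}.
\end{proposition}

The solution $u_j$ consists of $j$ periods of a rescaled string laid along $\G_*$. This loop is in general only $C^{1,1}$. It may leave the boundary, and it need not be isolated.

There are three main difficulties. First, the energy of one period is an increasing and concave function of its length, so the curve has to minimize while the spacing of the periods has to maximize. Second, the displacements of the periods are not small, and must be treated by a nonlinear change of variables. Third, the wave $\Psi$ causes a resonance of the kind found in \cite{MM,DMP}, and the boundary shifts its phase by an unbounded amount. We identify this shift with a derivative of the energy of the curve with respect to $j$. A variant of Struwe's monotonicity trick \cite{St} then makes it the same for all almost minimizing curves. This step replaces non-degeneracy.

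Several other ideas are borrowed. The bifurcation of periodic solutions is Dancer's \cite{Da}; see also \cite{Lu}. Chains of spikes or spheres along geodesics appear in \cite{AMW,BM}, and the number of bubbles is the large parameter in \cite{WY}. For Theorem \ref{T2} we use the logarithmic limit of the power nonlinearity \cite{WZ}, in analogy with black strings in large dimension \cite{EST}.

Section \ref{S2} describes the interaction with the boundary and constructs a family of curves. Section \ref{S3} builds approximate solutions. Section \ref{S4} proves Theorem \ref{T3}, using two linear results established in Section \ref{S5}. The Appendix proves Proposition \ref{Pstr}.

\section{Setting up the problem near a shortest loop}\label{S2}

\subsection{Notation and conventions}
Until the Appendix, $W$ is a fixed admissible string and $N\ge7$. We normalize $l_\Omega=1$ and solve \eqref{P} in $\Omega_j=j\Omega$. The relevant scales are
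$$d=j^{\frac1{N-1}}\le j^{\frac16},\quad \e=dj^{-\frac12},\quad \e_1=d^{\frac13}\e,\quad \ell=(jd)^{\frac12},\quad \rho=j^{\frac12},\quad \omega=(\e/j)^{\frac12}.$$
The symbol $\ls$ hides constants independent of $j$, and $\lx$ also hides a power of $\log j$. We fix a smooth cut-off $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and write $r=(1+|x|^2)^{1/2}$. Set
$$e(u)=\tfrac12|\na u|^2-\tfrac{u^{p+1}}{p+1},\qquad J(u)=\int_{\Omega_j}e(u),\qquad \cT(u)=e(u)I-\na u\otimes\na u.$$

Let $\tau=(p-1)(N-2)-2\in(\frac43,2)$. Then $W^{p-1}\ls r^{-2-\tau}$ and $W=c_0|x|^{2-N}(1+O(r^{-\tau}))$ at infinity, with $c_0>0$. The functions $W_t$ and $\Psi$ decay exponentially in $x$, since they have no Fourier mode of frequency zero. Moving planes give $x\cdot\na_xW<0$ for $x\neq0$. Hence $L\ge0$ on functions with zero spherical means in $x$, and there its only Bloch solutions are the combinations of the $\pa_{x_k}W$. Since $\operatorname{div}\cT(W)=0$, testing with the fields $(x,0)$ and $(0,f(t))$ gives
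\begin{equation}\label{poh}
E:=\int_\cC e(W)>0,\qquad \int_\cC W_t^2=\s E,\qquad T:=\int_{\R^N}\cT_{tt}(W)\,dx=(1-\s)E .
\end{equation}

Fix a radial bump $\varrho\ge0$ supported in $B_{1/4}\subset\R^n$. A \emph{center} of $u$ is a point $m$ with $\int u(m+y)\,y\varrho(y)\,dy=0$. The matrix $\int\na W\otimes y\varrho$ is negative definite. So a function close to a copy of $W$ has a unique center near each maximum of that copy, and it depends smoothly on the function.

\subsection{The string near a flat wall}
Let $Z_1$ be the periodization in $t$ of $x_1\varrho$.

\begin{lemma}\label{Lwall}
For large $D$ there is a positive solution $W_D$ of
$$-\Delta W_D=W_D^p+\la_DZ_1\ \text{ in }\{x_1>-D\},\qquad W_D=0\ \text{ on }\{x_1=-D\},\qquad\int_\cC W_DZ_1=0,$$
which is even and $1$-periodic in $t$, radial in $(x_2,\dots,x_N)$, and $C^1$ in $D$. It satisfies
\begin{equation}\label{wall}
|\la_D|\ls D^{2-N},\qquad|\na^k(W_D-W)|+D|\na^k\pa_DW_D|\ls(D+r)^{2-N}r^{-k}\quad(k\le2),
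\end{equation}
and $|\pa_tW_D|\ls e^{-r}$. The function $V(D)=\int_{\cC\cap\{x_1>-D\}}e(W_D)-E$ is $C^2$ and tends to $0$ at infinity. For some $c>0$,
\begin{equation}\label{V}
V'(D)=-cD^{1-N}(1+O(D^{-\tau})),\qquad V''(D)=c(N-1)D^{-N}(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
Let $G_D$ be the periodic Green operator of the half-space, extended by zero. We solve $W_D=G_D((W_D)_+^p+\la_DZ_1)$ together with the constraint. Use the norm $\sup r^\beta|\cdot|$ with $0\le\beta<N-2$. As $D\to\infty$, the linearization at $W$ converges in operator norm to that of the whole space. The latter is invertible, because the kernel of $L$ in our symmetry class is spanned by $\pa_1W$ and $\int Z_1\pa_1W\ne0$. The error of $W$ is the harmonic extension of its boundary values, which is $O((D+r)^{2-N})$.

The implicit function theorem, with $\beta$ near $N-2$, gives $W_D$, and the maximum principle gives its positivity. Translating the wall to a fixed position shows that it is $C^1$ in $D$. Both $W_D-W$ and $D\pa_DW_D$ solve linear problems of the same type, with harmonic data $O((D+r)^{2-N})$. We estimate them with $\beta=0$, and then with $\beta$ near $N-2$ followed by one more application of $G_D$. Elliptic estimates give \eqref{wall}. The function $\pa_tW_D$ vanishes on the wall and for $t=0,\frac12$, so it decays exponentially.

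Hadamard's formula gives $V'=-\frac12\int_{x_1=-D}(\pa_1W_D)^2$. By \eqref{wall} and Green's representation,
\begin{equation}\label{flux}
\pa_1W_D=2c_0\pa_1|x|^{2-N}+O(D^{-\tau}|x|^{1-N})\quad\text{on the wall},
\end{equation}
which yields $V'$. Next, $V''=-\int_{x_1=-D}\pa_1W_D\,\pa_1\psi$ with $\psi=(\pa_D-\pa_1)W_D$. By \eqref{wall}, $D^{N-1}\psi(Dx,t)$ converges to the decaying harmonic function in $\{x_1>-1\}$ with zero boundary values and singularity $-c_0\pa_1|x|^{2-N}$. This yields $V''$.
\end{proof}

We extend $V$ to $(0,\infty)$ so that $(-1)^kV^{(k)}\simeq D^{2-N-k}$ for $k\le2$.

\subsection{A finite dimensional family of curves}
Let $\delta_1$ be smooth on $\R^n$, positive exactly in $\Omega$, equal to the signed distance near $\pa\Omega$, and constant at infinity. Put $\delta(y)=j\delta_1(y/j)$, $\TT=\R/j\Z$, and
$$\cA(\gamma)=\int_\TT\tfrac T2(|\gamma'|^2-1)+V(\delta(\gamma))\,ds .$$
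Here $j$ may be any large real number. For a non-contractible loop in $\Omega_j$ the first term has nonnegative integral. Pushing a shortest loop inward by $d$ shows that the infimum $A_0$ over such loops is $O(d)$. Loops of bounded action stay away from $\pa\Omega_j$, so $A_0$ is attained at some $\G_0$.

If $D=\delta(\G)$ has its minimum in the collar where $|\na\delta|=1$, then at that point
\begin{equation}\label{mp}
0\le D''=\na\delta\cdot\G''+O(|\G'|^2/j).
\end{equation}
For $\G_0$ we have $T\G_0''=V'\na\delta$ and $|\G_0'|^2\ls1+V$. Hence $|V'(D)|\ls1/j$, that is, $D\ge3c_*d$. We take $c_*>0$ so small that this conclusion persists when a force of size at most $1/j$ is added.

Modify $V$ on $(-\infty,c_*d)$ so that it is convex and $C^2$ on $\R$, with $|V'|\ls1/j$. Then $\na^2(V\circ\delta)\ge-Cj^{-2}$. Let $M$ be a large integer independent of $j$. Put $s_i=ij/M$ and $k_i(s)=\ell^{-1}k((s-s_i)/\ell)$, where $k\geq0$ is a fixed bump of integral one. By Poincar\'e's inequality, $\cA$ is uniformly convex on the affine space
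$$\Big\{\gamma:\ \int k_i\gamma=q_i,\ i\in\Z/M\Z\Big\},\qquad q\in(\R^n)^M .$$
So, as in \cite{AZ}, it has a unique minimizer $\G=\G_q$ there, and $A(q)=\cA(\G_q)$ is $C^1$, with
\begin{equation}\label{EL}
-T\G''+V'(D)\na\delta(\G)=\sum_i\la_ik_i,\qquad\la_i=\pa_{q_i}A .
\end{equation}
Let $\cQ$ be the component of $\{A<A_0+\e\}$ containing the parameter of $\G_0$. Write
$$v=|\G'|,\qquad\bt=\G'/v,\qquad\bt_i=\bt(s_i),\qquad\vt=\tfrac T2(v^2-1)-V(D).$$
Then $\vt'=-\sum k_i\,\la_i\cdot\G'$, so $\vt$ equals a constant $\vt_i$ between the supports of $k_i$ and $k_{i+1}$.

\begin{lemma}\label{Lcurve}
For $q\in\cQ$ the loop $\G$ lies in $\Omega_j$ and is not contractible. With constants independent of $M$,
\begin{equation}\label{c1}
D\gtrsim d,\quad\int D^{2-N}\ls d,\quad|\G''|+\ell|\G'''|\ls\frac1j,\quad D'^2\ls\frac Dj,\quad|\la_i|\ls\sqrt{\frac\e\ell}.
\end{equation}
The mean of $\vt$ is $o(\omega)$, and
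\begin{equation}\label{c2}
|\vt|+|v-1|\ls\omega,\qquad\int|v'|+\int D^{1-N}\sqrt{D/j}\ls\sqrt{d/j},\qquad\la_i\cdot\bt_i=\vt_{i-1}-\vt_i+o(\omega).
\end{equation}
As $j\to\infty$, the loops $\G(j\,\cdot)/j$ subconverge in $C^1$ to simple shortest non-contractible loops of $\overline\Omega$.
\end{lemma}

\begin{proof}
Suppose that $\G$ is non-contractible and $D>2c_*d$. Move $\G$ in the direction $-\la_i$ by a bump of width comparable to $\ell$ and height $h=\sqrt{\e\ell}=d^{3/4}$. Since $V''\ls d^{-N}=\ell^{-2}$, we get
$$A_0\le A_0+\e-h|\la_i|+Ch^2/\ell .$$
This bounds $\la_i$, and shows that the right side of \eqref{EL} is $o(1/j)$. Then \eqref{mp} gives $D\ge3c_*d$. By connectedness this holds on all of $\cQ$. Now \eqref{c1} follows from \eqref{EL} and $\cA(\G)\ls d$. The bound on $D'$ holds because $D>0$ and $|D''|\ls1/j$.

The mean of $\vt$ is $O(d/j)=o(\omega)$. Reparametrizing by $(\mathrm{id}+\psi)^{-1}$ changes $\cA$ by $-\int\vt\psi'+O(\int\psi'^2)$. Hence $\int\vt^2\ls\e$ and $|\vt_i|\ls\omega$. On the support of $k_i$ we have $\la_i\cdot\G'=\la_i\cdot\G'(s_i)+O(|\la_i|\ell/j)$, and $|\la_i|\ell/j=o(\omega)$. Integrating the equation for $\vt'$ gives \eqref{c2}.

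The rescaled loops are bounded in $C^2$. A limit is non-contractible and has unit speed and length one. A double point would split it into two shorter loops, one of them non-contractible.
\end{proof}

In particular $\G$ has a tubular neighborhood of radius comparable to $j$. All estimates below are uniform in $q\in\cQ$. We shall often use
\begin{equation}\label{c3}
\int D^{4-2N}+\frac1j\int D^{3-N}\ls\e^2,\qquad\sqrt{d/j}=d^{-1/2}\e .
\end{equation}
The phase of the resonance will be governed by
$$P(\G)=-\int_\TT DV'(D)\,ds=O(d).$$

\begin{lemma}\label{Lphase}
Given $c_1\in\R$, there are arbitrarily large integers $j$ such that
\begin{equation}\label{nr}
\operatorname{dist}\big(j\theta-c_1P(\G_q),\,2\pi\Z\big)\ge\theta/3\qquad\text{for all }q\in\cQ.
\end{equation}
\end{lemma}

\begin{proof}
Let $j$ range over $[j_0,ej_0]$, and evaluate $d$ and $\e$ at $j_0$. For a loop $\gamma:\R/\Z\to\Omega$ put
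$$f_\gamma(\log j)=\int_0^1\tfrac T2(|\gamma'|^2-1)+V(j\delta_1(\gamma)),$$
with the unmodified $V$. This is $\cA/j$ for the dilated loop, and $f_\gamma'=-P/j$. If $\gamma$ comes from some $\G_q$, then $|f_\gamma''|\ls d/j_0$ on the whole range.

Let $h=d^{-3/2}$, so that $\e\le h^2d$. Suppose that $\gamma$ and $\tilde\gamma$ come from the families at $j$ and $\tilde j$, with $h\le\log(\tilde j/j)\le2h$. Each is minimal at its own parameter up to $O(\e/j_0)$. Adding these two inequalities and using Taylor's formula, we get
$$\tilde P/\tilde j\ge P/j-Chd/j_0 .$$
Choose a minimizer at each point $\log(j/j_0)=3kh$. Since $0\le P/j\ls d/j_0$, one of the successive increments of $P/j$ is at most $Chd/j_0$. On the middle third of that interval, $P/j$ is therefore constant up to $O(hd/j_0)$, for all $j$ and all $q$.

This third contains two consecutive integers. For both of them $P(\G_q)=P_*+O(d^{-1/2})$, with the same $P_*$. One of them satisfies \eqref{nr}.
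\end{proof}

\section{Construction of approximate solutions}\label{S3}

\subsection{The ansatz}
From now on $j$ is an integer. The normal bundle of $\G$ is orientable, so there is a periodic orthonormal frame $O(s)=(\mathbf e_1,\dots,\mathbf e_N,\bt)$ with $|O'|+\ell|O''|\ls1/j$. We use the coordinates
\begin{equation}\label{fermi}
\Phi(x,s)=\G(s)+v(s)\sum x_k\mathbf e_k(s),\qquad\na\Phi=vO(I+Z_\Phi),\qquad|Z_\Phi|\ls r/j .
\end{equation}
The curvature and torsion terms in $Z_\Phi$ have zero average under the action of $O(N)$. So the average of $Z_\Phi$ is $O(r|v'|)$. Outside the tube we let $r\simeq\operatorname{dist}(\cdot,\G)$.

Where $D\le20\rho$, let $\bn(s)\in\R^N$ be the unit vector in the direction of $(\na\delta(\G)\cdot\mathbf e_k)_k$. Let $W_{D,\bn}$ be $W_D$ rotated so that $\bn$ is the inner normal of the wall. The function $\chi_w=\chi(4\delta/r)$ is supported where $r\gtrsim D$. There $\delta=D+v\,\bn\cdot x+O(r^2/j)$, by \eqref{c1}. Put
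$$\hat W=W+\chi\Big(\frac D{10\rho}\Big)(W_{D/v,\bn}-W),\qquad\tilde x=x+\chi_w\Big(\frac{\delta-D}v-\bn\cdot x\Big)\bn,$$
$$\tilde U=v^{-a}\chi(r/\rho)\,\hat W(\tilde x,s)\in H^1_0(\Omega_j),\qquad U=G\tilde U^p,$$
where $G$ is the Green operator of $\Omega_j$. The change from $x$ to $\tilde x$ alters \eqref{fermi} by $O(r/j)$, and only where $r\gtrsim D$. Let $\pa^{\rm sl}$ denote the derivative in $s$ through $D$, $v$ and $\bn$. By \eqref{wall}, \eqref{c1} and \eqref{c3},
\begin{equation}\label{slow}
|\pa^{\rm sl}\hat W|+r|\pa^{\rm sl}\na\hat W|\ls(jD)^{-1/2}(D+r)^{2-N},
\end{equation}
and the right side has $L^2$ norm $O(\e)$.

If $w\in H^1(\Omega_j)$ vanishes on $\pa\Omega_j\cap\{r\ge3\rho\}$, then
\begin{equation}\label{hardy}
\int_{\Omega_j}\frac{w^2}{r^2}+\int_{\pa\Omega_j}\frac{w^2}r\ls\int_{\Omega_j}|\na w|^2 .
\end{equation}
To see this, extend $w$ to $\R^n$ with comparable Dirichlet norm, use Hardy's inequality on the normal discs, and use the trace inequality on the sets $B_y=\Omega_j\cap B(y,r(y)/10)$.

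We use two known facts about Green's function, both invariant under dilation \cite{Zh,KV}:
$$G(y,z)\simeq|y-z|^{2-n}\min\Big(1,\frac{\delta(y)\delta(z)}{|y-z|^2}\Big),\qquad\frac{G(y,z)G(z,y')}{G(y,y')}\ls\frac{\delta(z)}{\delta(y)}G(y,z)+\frac{\delta(z)}{\delta(y')}G(y',z).$$
Set $\hat U=U/(r\min(r,\delta))$ and
$$\|f\|_{**}=\sup_y\Big(\frac1{|B_y|}\int_{B_y}|f/\hat U|^{2n}\Big)^{\frac1{2n}},\qquad\|w\|_*=\sup\frac{|w|}U+\sup\frac{|\na w|}{r\hat U}+\|\na^2w\|_{**}.$$

\begin{lemma}\label{LU}
We have $\|\na(U-\tilde U)\|_2\ls\e$, $|\na^kU|\ls r^{2-N-k}$ for $k\le2$, $\|U\|_*\ls1$, and $\|\Delta U+U^p\|_{**}\le j^{-c}$ for some $c>0$. If $f$ is supported in a dyadic region $\{R\le r\le2R\}$, then
\begin{equation}\label{3G}
\|Gf\|_*\ls\|f\|_{**}.
\end{equation}
\end{lemma}

\begin{proof}
Write $J'(\tilde U)w$ in the coordinates $(\tilde x,s)$ and use the equation for $W_D$. What remains comes from $Z_\Phi$, $v'$, $\la_D$, \eqref{slow} and the cut-offs. By \eqref{hardy} and \eqref{c3} it is $O(\e\|\na w\|_2)$. This is the first estimate. The second follows from $\tilde U^p+r|\na\tilde U^p|\ls r^{-N-\tau}$.

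The lower bound for $G$ gives $U\gtrsim r^{2-N}\min(1,d\delta/r^2)$, so $\hat U\gtrsim r^{-N-1}$. On $B_y$, the sources within distance $r(y)/2$ of $y$ contribute $O(r^{-N-\tau})$ to $\hat U$. The contribution of the others is comparable to a constant. So $\hat U$ is comparable to a constant on $B_y$, and the $W^{2,2n}$ estimates give
$$\|w\|_*\ls\sup|w|/U+\|\Delta w\|_{**}\qquad\text{for }w\in H_0^1 .$$
Also $\tilde U^p+U^p\ls r^{1-\tau}\hat U$. This bounds $\|U\|_*$, and it bounds the error for $r\ge j^{c'}$. For $r\le j^{c'}$ with $c'$ small, interpolate between the $L^2$ and Lipschitz bounds for $U-\tilde U$.

Finally, since $U$ is the potential of a nonnegative function, the second inequality for $G$ gives
$$\frac{G|f|}U\ls\sup_y\int\Big(\frac{|y-z|^{2-n}}{r^2}+\frac{|y-z|^{1-n}}r\Big)\frac{|f|}{\hat U}\,dz .$$
On a dyadic region this is $\ls\|f\|_{**}$, by H\"older's inequality on the sets $B_z$.
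\end{proof}

\subsection{Coordinates around the approximate solution}
The centers $c_l$ of $U$, $l\in\Z/j\Z$, satisfy $\sum|c_l-\G(l)|^2\ls\e^2$. For displacements $\z_l\in\R^n$ put $\dot\z_l=\z_{l+1}-\z_l$ and $\beta_l=\na\delta(\G(l))\cdot\z_l$. We interpolate sequences linearly when convenient. Define
$$\|\z\|^2=\sum_l|\dot\z_l|^2+j^{-2}|\z_l|^2+D(l)^{-N}\beta_l^2 .$$
Then
\begin{equation}\label{sup}
\|\G'\|\ls j^{-1/2},\qquad|\z_l|\ls j^{1/2}\|\z\|,\qquad|\beta_l|\ls D(l)\,\|\z\|/\e_1 .
\end{equation}
Only the last bound needs proof. For $D=D(l)\ge d^{4/3}$ it follows from the second. Otherwise note that $D(s)\simeq D$ on an interval of length $\sqrt{jD}\ls D^{N/2}$, and that $\|\dot\beta\|_2\ls\|\z\|$. Hence $\beta_l^2/D^2\ls D^{N-5/2}j^{-1/2}\|\z\|^2\le\|\z\|^2/\e_1^2$.

Fix a smooth $\varphi(x,t)\ge0$, radial in $x$, equal to $1$ on $B_{1/3}$ and supported in $|t|\le r$, such that $\sum_l\varphi(x,t-l)=1$ and $|\na^k\varphi|\ls r^{-1-k}$. Define
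$$X=\chi(r/\rho)\sum_l\varphi(x,s-l)\z_l,\qquad\Theta_\z(y)=y+X-\chi_w\,[\delta(y+X)-\delta(y)]\,\na\delta(y+X).$$
Put $\nu=\na\delta$. The part of $\Theta_\z$ that is linear in $\z$ is $X-g\nu$, where $g=\chi_w\,\nu\cdot X$. Let $\bar\z(s)$ be the maximal function of $|\dot\z_l|+|\z_l|/j$. Then $|\na X|\ls\bar\z$ for $r\le\rho$, and
\begin{equation}\label{g}
g=\chi_w\chi(r/\rho)\beta(s)+g_1,\qquad|g_1|+r|\na g_1|\ls r\bar\z\,\mathbf 1_{r\gtrsim D}.
\end{equation}
Consequently
\begin{equation}\label{gL2}
\int r^{2-2N}|\na X|^2\ls\|\z\|^2,\qquad\int r^{-2N}(g^2+r^2|\na g|^2)\ls\sum D^{-N}\beta^2+d^{2-N}\|\z\|^2 .
\end{equation}
For $k\geq2$, the $k$-th derivative of $\na\Theta_\z$ in $\z$ is supported in $r\gtrsim d$. It is bounded by $j^{1-k}r^{-1}$ times a product of local averages of the $k$ directions. In particular its integral against $r^{2-2N}$, for $k=2$, is $O(j^{-2}\sum|\z_l|^2)$. By \eqref{sup},
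$$|\na\Theta_\z-I|+r|\na^2\Theta_\z|\ls\|\z\|/\e_1 .$$
So, when $\|\z\|/\e_1$ is small, $\Theta_\z$ is a diffeomorphism of $\overline\Omega_j$. Near $c_l$ it is the translation by $\z_l$.

Let $\cH$ be the space of pairs $\phi=(\z,w)$ with $w\in H^1_0(\Omega_j)$ and $\int w(c_l+y)y\varrho\,dy=0$ for all $l$. Its norm is given by $\|\phi\|^2=\|\z\|^2+\|\na w\|_2^2$. We look for a solution of the form
$$u=(U+w)\circ\Theta_\z^{-1}.$$
Its centers are $m_l=c_l+\z_l$, and
\begin{equation}\label{E}
\cE(\phi):=J(u)=\int\Big(\tfrac12|\na\Theta_\z^{-T}\na(U+w)|^2-\tfrac{(U+w)^{p+1}}{p+1}\Big)\det\na\Theta_\z .
\end{equation}
Every variation of $u$ corresponds to an element of $\cH$, whose first component is the variation of the centers.

Let $\cX\subset\cH$ carry the norm $\|\phi\|/\e_1+\|w\|_*$. Let $\cY$ consist of the $\mathcal F\in\cH'$ with $\mathcal F(0,w)=\int fw$ for some $f$, with norm $\|\mathcal F\|_{\cH'}/\e_1+\inf\|f\|_{**}$. Differentiate \eqref{E} and use the bounds above, together with \eqref{hardy} and Lemma \ref{LU}. On a small fixed ball of $\cX$, where $|w|\le U/2$, this gives
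\begin{equation}\label{multi}
|\cE^{(k)}[\phi_1,\dots,\phi_k]|\ls\|\phi_1\|\,\|\phi_2\|\prod_{i\ge3}\|\phi_i\|_\cX,\qquad k\ge2 .
\end{equation}
The function representing $\pa_w\cE$ is the pulled-back equation. Its derivatives are bounded in $\|\cdot\|_{**}$, because $\|U\|_*\ls1$. Hence $\cE':\cX\to\cY$ is smooth on that ball, and its derivatives of each positive order are bounded uniformly in $j$.

\subsection{The error and the energy}
For $h\in\R$ put $C^h_i\z=\sum_lk_i(l+h)\z_l$, and write $C=C^0$.

\begin{proposition}\label{Perr}
Let $\tilde\la_i=\la_i-(1+\s)(\la_i\cdot\bt_i)\bt_i$. Then
\begin{gather}
\Big|\cE'(0)\phi-\sum\tilde\la_i\cdot C_i\z\Big|\lx\e\|\phi\|,\label{err}\\
\cE(0)=jE+A(q)-\frac{1+\s}{2T}\int\vt^2+o(\e).\label{en}
\end{gather}
\end{proposition}

\begin{proof}
We have $\cE'(0)\phi=\int(\tilde U^p-U^p)w+\int\cT(U):\na(X-g\nu)$. The first term is $O(\e\|\phi\|)$. In Steps 1--3, $\approx$ denotes equality up to $O(\e\log j\,\|\z\|)$. By Lemma \ref{LU}, \eqref{slow} and \eqref{gL2}, we may replace $\cT(U)$ by the stress of $v^{-a}\hat W$, computed with $D,v,\bn$ frozen and $Z_\Phi=0$. The cut-offs at scale $\rho$ contribute $O(\rho^{1-N}\sum|\z_l|+\rho^{2-N}\log j\sum|\dot\z_l|)\approx0$.

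\emph{Step 1: the field $X$.} By \eqref{wall}, $\int|\cT(W_D)-\cT(W)|\,dx\ls D^{2-N}\log D$. So by \eqref{c3} we may replace $\hat W$ by $W$. Since $\operatorname{div}\cT(W)=0$, an integration by parts leaves
$$-\iint X\cdot(v^{-\s}O)'\,\cT(W)e_n,\qquad e_n=(0,1).$$
As $|(v^{-\s}O)'|\ls1/j$, we may replace $X$ by $\z(s)$. By \eqref{poh}, $\int\cT(W)e_n\,dx=Te_n$. Thus
$$\int\cT(U):\na X\approx T\int v^{-\s}\bt\cdot\z'\,ds .$$

\emph{Step 2: the field $-g\nu$.} The term $g_1$ and the derivatives of $\beta$ and $\nu$ contribute $\ls\int D^{2-N}\bar\z\approx0$. The derivative of $\chi_w$ through $D(s)$ contributes $\ls\int D^{1-N}|D'||\beta|\approx0$. What remains, in coordinates with $\bn$ along $x_1$, is
$$-\int\beta(s)\int\sum_{k\le N}\cT_{1k}(W_D)\,\pa_k\chi_w\,dx\,ds .$$
Here we have dropped the factors $v$, at a cost $\omega\int D^{1-N}|\beta|\ls\omega d^{1/2}\|\z\|$. Freezing $\beta$ and $D$ on each period produces errors of the same two kinds as above. By the divergence theorem, the inner integral over one period equals $\frac12\int_{\rm wall}|\na W_D|^2=-V'(D)$. So this part is $\approx\int V'(D)\beta\,ds$.

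\emph{Step 3.} We have $Tv^{-\s}\bt=T\G'-(1+\s)\vt\G'+O(V+\vt^2)$. By \eqref{EL},
$$\cE'(0)(\z,0)\approx\sum\la_i\cdot C_i\z+(1+\s)\int(\vt'\G'+\vt\G'')\cdot\z .$$
Again by \eqref{EL}, $|\int\vt\G''\cdot\z|\ls\omega d^{1/2}\|\z\|$. Also $\vt'\G'=-\sum k_i[(\la_i\cdot\bt_i)\bt_i+O(d^{3/4}/j)]$. With \eqref{sup} this proves \eqref{err}.

\emph{Step 4: the energy.} Lemma \ref{LU} gives $J(U)=J(\tilde U)+O(\e^2)$. Expand $J(\tilde U)$ in the coordinates $(\tilde x,s)$. The terms quadratic in $Z_\Phi$, $v'$ and $\pa^{\rm sl}\hat W$, and the cut-off terms, are $O(\e^2)$. The linear terms are as follows.
\begin{itemize}
\item The term $\cT(W):Z_\Phi$ contributes $O(\int|v'|)$, by averaging over $O(N)$.
\item Replacing $W$ by $\hat W$ in it, and $x$ by $\tilde x$, costs $j^{-1}\int D^{3-N}\ls\e^2$.
\item The term $\pa_t\hat W\,\pa^{\rm sl}(v^{-a}\hat W)$ contributes $O(\sqrt{d/j})$, by \eqref{c2} and the exponential decay of $\pa_t\hat W$.
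\end{itemize}
Averaging the frozen density over each period costs $O(\sqrt{d/j}\,\log j)$. Hence
$$\cE(0)=\int\big(Ev^{1-\s}+V(D)\big)ds+o(\e).$$
Finally, $Ev^{1-\s}=E+\frac T2(v^2-1)-\frac{1+\s}{2T}(\vt+V)^2+O(\omega^3)$, which gives \eqref{en}.
\end{proof}

\section{The existence result: proof of Theorem \ref{T3}}\label{S4}

\subsection{A constrained problem}
We measure the amplitude of the resonant wave by
$$\fa_l(u)=(\varrho_1*u)\big(m_l+t_0(m_{l+1}-m_l)\big),$$
where $\varrho_1\ge0$ is a radial bump with small support and $t_0$ is small. At $u=W$, the derivative $\fa_0'\Psi$ is a mollification at $(0,t_0)$ of $\Psi+c(1+t_0(e^{i\theta}-1))W_t$, where $ce_n$ is the variation of $m_0$.

Suppose that $\Psi+c(1+t(e^{i\theta}-1))W_t$ vanished on the axis for small $t$. By analyticity it would vanish on the whole axis, and boundedness would force $c=0$. Then $\Psi\equiv0$, since its lowest order term in $x$ would be a nonconstant radial harmonic polynomial. So we can fix $t_0$ and $\varrho_1$, and normalize $\Psi$, in such a way that $\fa_0'\Psi=1$.

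Let $\Pi$ be the projection of $\ell^2(\Z/j\Z)$ onto the frequencies within a small fixed distance $\ka_0$ of $\pm\theta$. Given $h\in\R$ and $\alpha$ in the range of $\Pi$, we seek $\phi$, $\Lambda\in(\R^n)^M$ and $\mu=\Pi\mu$ with
\begin{equation}\label{con}
\cE'(\phi)=\Lambda\cdot C^h+\mu\cdot\fa'(\phi),\qquad C^h(c+\z)=q,\qquad\Pi\fa(\phi)=\alpha .
\end{equation}
This says that $u$ is a critical point of $J$ under the constraints $C^hm(u)=q$ and $\Pi\fa(u)=\alpha$, a statement which does not depend on our coordinates.

We norm the values of $C$ by $|z|_\star=\inf\{\|\z\|:C\z=z\}$, and $\Lambda$ by the dual norm. Bumps of width $\ell$ show that $|z|_\star\ls\ell^{-1/2}|z|$. We use the $\ell^2$ norm for $\mu$ and $\alpha$.

\begin{proposition}\label{Plin}
For $M$ large and $j$ large, the map
$$(\phi,\Lambda,\mu)\mapsto\big(\cE''(0)\phi-\Lambda\cdot C-\mu\cdot\fa'(0),\ C\z,\ \Pi\fa'(0)\phi\big)$$
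has a uniformly bounded inverse for the norms of $\cH$ and $\cH'$. For the norms of $\cX$ and $\cY$, with the other components divided by $\e_1$, the inverse is $O(\log j)$.
\end{proposition}

The proof is given in Section \ref{S5}.

\begin{lemma}\label{Lsol}
For $|h|\le d$ and $\|\alpha\|\le\e$, Problem \eqref{con} has a solution with
\begin{equation}\label{sol}
\|\phi\|_\cX\le j^{-c},\qquad\|\phi\|+\|(\Lambda-\tilde\la)\cdot C\|_{\cH'}+\|\mu\|\lx\e .
\end{equation}
At $h=0$, $\alpha=0$, we have $\|\mu\|=O(j^{-k})$ for every $k$. The same bound holds for the blocks of $H:=\pa_\alpha\mu$ that connect the frequencies near $\theta$ with those near $-\theta$.
\end{lemma}

\begin{proof}
Summation by parts and \eqref{c1} give
$$C^hc-q=-hC\G'+O(d^2/j+\e\ell^{-1/2}),\qquad|(C^h-C)\z|\ls d\ell^{-1/2}\|\z\|,$$
with the same bounds for the derivatives of the remainders in $h/d$. By \eqref{sup}, $|C^hc-q|_\star\ls\e$. The sequence $\fa_l(U)$ is a smooth function of $v(l)$, up to $O(\e)$ in $\ell^2$. Since $\|v'\|_2\ls\e$, we get $\|\Pi\fa(U)\|\ls\e$.

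By \eqref{err} and Lemma \ref{LU}, the triple $(0,\tilde\la,0)$ therefore solves \eqref{con} up to $O(j^{-c})$ in the second set of norms. The implicit function theorem gives a solution with $\|\phi\|_\cX\le j^{-c}$, after decreasing $c$. In those norms, its derivatives of each order in $(h/d,\alpha/\e)$ are $\lx1$. The first part of Proposition \ref{Plin} and \eqref{multi} give the rest of \eqref{sol}.

There is only one solution satisfying
\begin{equation}\label{uniq}
\|\z\|=o(\e_1),\qquad|w|+r|\na w|=o(r^{2-N}),\qquad\|\mu\|=o(1),
\end{equation}
because on this convex set $\cE''-\cE''(0)$ and $\fa'-\fa'(0)$ are $o(1)$ on $\cH$.

Let $h$ be a bounded integer and let $\mathsf S$ be the shift of sequences. Take the solution $u$ for $(0,\alpha)$ and rename its centers $m'_l=m_{l+h}$. It then solves the problem for $(h,\mathsf S^h\alpha)$, with multiplier $\mathsf S^h\mu$. Its new coordinates are
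$$\z_l'=c_{l+h}-c_l+\z_{l+h},\qquad w'=(U+w)\circ\Sigma-U,\qquad\Sigma=\Theta_\z^{-1}\circ\Theta_{\z'}.$$
Here $\|\z'\|\lx\e$, $|\Sigma-\mathrm{id}|\ls1$ and $\na\Sigma=I+o(1)$. For $r\ge R$ this gives $|w'|+r|\na w'|\le(C/R+o(1))r^{2-N}$. For $r\le R$ the map $\Sigma$ tends to the translation by $h$ periods, so $w'\to0$ in $C^1$. Thus \eqref{uniq} holds, and
$$\mu(h,\mathsf S^h\alpha)=\mathsf S^h\mu(0,\alpha).$$
Taking $k$-th differences in $h$, we obtain
$$\|(\mathsf S-I)^k\mu(0,0)\|\lx d^{-k},\qquad\|(\operatorname{Ad}_{\mathsf S}-I)^kH\|\lx d^{1-k},\qquad\operatorname{Ad}_{\mathsf S}H=\mathsf SH\mathsf S^{-1}.$$
Since $\theta,2\theta\notin2\pi\Z$, the operator $\mathsf S-I$ is uniformly invertible on the range of $\Pi$, and $\operatorname{Ad}_{\mathsf S}-I$ is uniformly invertible on the blocks in question.
\end{proof}

\begin{proposition}\label{Pres}
There is a constant $c_1$, depending only on $W$, such that \eqref{nr} implies $\|H^{-1}\|\le j^5$ for large $j$.
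\end{proposition}

This is also proved in Section \ref{S5}.

\subsection{Proof of Theorem \ref{T3}}
Take $j$ as in Lemma \ref{Lphase}, and $h=0$. By Lemma \ref{Lsol} and Proposition \ref{Pres}, the equation $\mu=0$ has a unique solution $\alpha$ in a ball of radius $j^{-C}$, and it is $O(j^{-k})$ for all $k$. Let $u_q>0$ be the corresponding function and put $F(q)=J(u_q)$.

The function $U$ and the maps $\Theta_\z$ do not depend on the choice of the frame, and they are continuous in $q$. By local uniqueness, the nearby solutions $u_{q'}$ can thus be computed in the coordinates attached to $q$. So $F\in C^1(\cQ)$ and $\na F=\Lambda$. It remains to find a critical point of $F$.

Define $y(q)\in\R^M_0=\{y:\sum y_i=0\}$ by $\sqrt M\omega\,y_i=\vt_i-\frac1M\sum_k\vt_k$. Put $\hat A=(A-A_0)/\e$ and $\hat F=(F-jE-A_0)/\e$. By Proposition \ref{Perr} and \eqref{sol},
\begin{equation}\label{AF}
\hat A-\hat F=\frac{1+\s}{2T}|y|^2+o(1).
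\end{equation}
Test \eqref{sol} with $\z=\psi\G'$, where $\psi=1$ on the support of $k_i$, $\psi=0$ on the other supports, and $|\psi'|\ls1/j$. Since $\|\z\|\ls j^{-1/2}$, we find with \eqref{c2} that
$$\bt_i\cdot\pa_{q_i}A=\vt_{i-1}-\vt_i+o(\omega),\qquad\bt_i\cdot\pa_{q_i}F=-\s(\vt_{i-1}-\vt_i)+o(\omega).$$
So, where $|y|$ is bounded below, the field $\sum(y_{i-1}-y_i)\,\bt_i\cdot\pa_{q_i}$ strictly increases $A$ and strictly decreases $F$.

Let $\mathcal B=\{q\in\cQ:\hat F\le\frac12,\ \hat A-\hat F\le\frac1{20}\}$. This set is compact. Let $\mathcal B^-\subset\mathcal B$ be the part where $\hat A-\hat F=\frac1{20}$. Suppose that $F$ has no critical point in $\mathcal B$. A partition of unity gives a smooth field that strictly decreases $F$ on $\mathcal B$ and strictly increases $\hat A-\hat F$ on $\mathcal B^-$. Every orbit leaves $\mathcal B$ through $\mathcal B^-$, and the exit time is continuous. As in Wa\.zewski's principle, we obtain a retraction $\pi:\mathcal B\to\mathcal B^-$. We extend it by the identity where $\hat A-\hat F\ge\frac1{20}$. By \eqref{AF}, $y\circ\pi$ does not vanish on $\{\hat F\le\frac12\}$.

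For $\eta\in\R_0^M$ with $|\eta|^2\le T/2$, let $\gamma_\eta=\G_0\circ(\mathrm{id}+\psi)$, where $\psi(0)=0$ and $\psi'=\sqrt M\omega\eta_i/T$ on $(s_i,s_{i+1})$. Put $q_i(\eta)=\int k_i\gamma_\eta$. Then
$$\cA(\gamma_\eta)=A_0+\e\,\frac{|\eta|^2}{2T}(1+o(1)).$$
So $q(\eta)\in\cQ$ and $\hat F(q(\eta))\le\frac12$. By uniform convexity, $\xi=\G_{q(\eta)}-\gamma_\eta$ satisfies $\|\xi'\|_2^2\le C\e|\eta|^2$. Integrating $\vt$ over $(s_i,s_{i+1})$ gives
$$\frac jM\big(\vt_i-\sqrt M\omega\eta_i\big)=T\int_{s_i}^{s_{i+1}}\G_0'\cdot\xi'+o(j\omega).$$
Integrate by parts, using $|\xi(s_i)|\ls\sqrt{\ell\e}$, $|\G_0''|\le C/j$ and Poincar\'e's inequality. We get $|y(q(\eta))-\eta|\le C|\eta|/M+o(1)$.

Let $M\ge3C$. On the sphere $|\eta|^2=T/2$ we then have $|y-\eta|\le|\eta|/2$, and hence $\hat A-\hat F>\frac1{20}$. So $\eta\mapsto y(\pi(q(\eta)))$ has degree one and no zero, which is absurd.

Therefore some $u_q$ solves \eqref{P} in $\Omega_j$. The function $u_j=j^au_q(j\,\cdot)$ solves it in $\Omega$. The concentration statement follows from \eqref{sol} and Lemmas \ref{Lcurve} and \ref{LU}.\qed

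\section{The linear theory: proofs of Propositions \ref{Plin} and \ref{Pres}}\label{S5}

If $\na\Theta=I+A$ with $A$ linear in $\z$, the Hessian of \eqref{E} at the origin is
\begin{multline}\label{Q}
\int|\na w-A^T\na U|^2+2\na U\cdot A^T(A^T\na U-\na w)-pU^{p-1}w^2\\
+2\tr A\,\big(\na U\cdot(\na w-A^T\na U)-U^pw\big)+\big((\tr A)^2-\tr A^2\big)e(U).
\end{multline}

\subsection{The straight string}
On $\R^N\times\TT$ take $U=W$ and $A=\na X^0$, where $X^0=\sum\varphi(x,t-l)\z_l$. The matrix $A$ depends only on $\xi=\dot\z$. We allow any $\xi\in\ell^2(\Z/j\Z;\R^n)$. Then \eqref{Q} defines a form $Q^0$ on the pairs $(\xi,w)$ with $\int w(le_n+y)y\varrho\,dy=0$. We use the norm $(\|\xi\|_2^2+\|\na w\|_2^2)^{1/2}$. The form splits into its radial, that is $O(N)$-invariant, and nonradial parts.

\begin{lemma}\label{Lflat}
The nonradial part of $Q^0$ is uniformly coercive. The radial part is uniformly invertible on the subspace where $\Pi\fa'=0$ and $\xi=\dot\psi e_n$ for a periodic $\psi$ with $C\psi=0$. For large $j$ the constants do not depend on $M$.
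\end{lemma}

\begin{proof}
Decompose into Bloch fibres $\ka\in\R/2\pi\Z$. On each fibre, inverting $-\Delta$ turns the equation into a compact perturbation of the identity in a weighted $L^2$ space. Since $N\ge3$ and $W^{p-1}\ls r^{-2-\tau}$, it is norm continuous in $\ka$, also at $\ka=0$. So it is enough to examine each fibre.

For $\ka\ne0$, the map $(\xi,w)\mapsto w-X^0\cdot\na W$ is an isomorphism onto the $\ka$-periodic $H^1$ functions. Since $W$ is a solution, it carries $Q^0$ to the form of $L$. That form is positive on nonradial functions. On radial functions it is non-degenerate unless $\ka=\pm\theta$. Since $\fa_0'\Psi\ne0$, it is non-degenerate on the kernel of $\fa_0'$ for $|\ka\mp\theta|\le\ka_0$.

For $\ka=0$ the block in $w$ is non-degenerate by (i), and it is positive on nonradial functions. The dilated and rotated string with period vector $e_n+\xi$ has energy $E|e_n+\xi|^{1-\s}$ per period. So the Schur complement in $\xi$ is $T\operatorname{diag}(1,\dots,1,-\s)$. This proves the lemma without the condition on $\xi$.

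That condition says that $\xi$ is orthogonal to $M$ bounded sequences $f_i$. They agree with the indicator functions of the intervals $(s_i,s_{i+1})$ except at $O(\ell)$ points. Their frequencies concentrate at $0$, so the inverse of the form satisfies
$$\langle(Q^0)^{-1}f_i,f_k\rangle=-\frac{j}{M\s T}(\delta_{ik}+o(1)).$$
Hence the restricted form is uniformly invertible as well.
\end{proof}

\subsection{Proof of Proposition \ref{Plin}}
The map $(C,\Pi\fa'(0))$ has a bounded right inverse: choose $\z$ first, and then add bumps to $w$ near the centers. So for the first claim we must show that $Q=\cE''(0)$ is uniformly invertible on the kernel $\cH_0$ of this map. On $\cH_0$ we have $j^{-2}\sum|\z_l|^2\ls M^{-2}\|\z\|^2$. Write $\iota$ for any quantity $O(1/M)+o(1)$.

\emph{Step 1: localization.} Take $\chi_{\rm in}^2+\chi_{\rm out}^2=1$, with $\chi_{\rm in}=1$ for $r\le d^{1/4}$, $\chi_{\rm in}=0$ for $r\ge d^{1/2}$, and gradients $O(1/(r\log j))$. Write $U_\nu=\nu\cdot\na U$. For $\phi\in\cH_0$ put
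$$\phi^0=(O^T\dot\z,\ \chi_{\rm in}w\circ\Phi),\qquad\tilde w=\chi_{\rm out}w+gU_\nu .$$
We claim that
\begin{equation}\label{loc}
Q(\phi)=Q^0(\phi^0)+\|\na\tilde w\|_2^2+\iota\|\phi\|^2,\qquad\|\phi\|^2\simeq\|\phi^0\|^2+\|\na\tilde w\|_2^2 .
\end{equation}
The second derivative of $\Theta_\z$ contributes $O(j^{-2}\sum|\z_l|^2)$. So we may use \eqref{Q} with $A=\na X-\nu\otimes\na g$; the terms with $\na\nu$ are smaller by a factor $\rho/j$. Every term containing $\na X$, or a power of $U$, is small in the region $r\ge R$ when $R$ is large. For bounded $r$, $U\to W$ in $C^1$. By \eqref{hardy}, the cut-offs split $\int|\na w|^2$ with an error $o(\|\phi\|^2)$.

This accounts for $Q^0(\phi^0)$. Writing $w$ for $\chi_{\rm out}w$, the remaining terms are
$$\int|\na w+U_\nu\na g|^2+2\na U\cdot(w_\nu\na g-g_\nu\na w).$$
Integrate by parts, using $w\in H_0^1$ and $\Delta U=O(r^{-N-\tau})$. The second term becomes $2\int g\na U_\nu\cdot\na w$, up to $o(\|\phi\|^2)$. The sum is then
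$$\int|\na\tilde w|^2-\int\na(g^2U_\nu)\cdot\na U_\nu .$$
Two more integrations by parts turn the last integral into $\int(g^2U_\nu)_\nu\Delta U$, plus terms with $\na\nu$, plus a boundary term containing $U_{\nu\nu}-\Delta U=O(|\na U|/j)$. By \eqref{gL2} all of these are $o(\|\phi\|^2)$. This proves the first claim.

On $\pa\Omega_j$ we have $\tilde w=gU_\nu$. Where $r\le3D\le\rho/3$, the lower bound for $G$ gives $U_\nu\gtrsim D^{1-N}$. So \eqref{hardy} and \eqref{g} yield
$$\sum D^{-N}\beta^2\ls\|\na\tilde w\|_2^2+o(\|\phi\|^2).$$
The indices with $D>\rho/9$ cause no trouble, because there $D^{-N}=o(j^{-2})$. Together with \eqref{gL2}, this proves the second claim.

\emph{Step 2: invertibility.} Let $\|\phi\|=1$, and let $\eta$ be the norm of $Q(\phi,\cdot)$ on $\cH_0$. Let $\phi_1^0=(\dot\psi e_n,w_1)$ be a unit vector in the radial subspace of Lemma \ref{Lflat}. The pair $\phi_1=(\psi\G',\chi_{\rm in}w_1\circ\Phi^{-1})$ is within $o(1)$ of $\cH_0$. Its displacement satisfies
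$$\sum D^{-N}\beta^2=\sum D^{-N}D'^2\psi^2\ls M^{-2}.$$
Polarizing \eqref{loc} and commuting the cut-offs by means of \eqref{hardy}, we get $Q(\phi,\phi_1)=Q^0(\phi^0,\phi_1^0)+\iota$.

The radial part of $\phi^0$ is within $\iota$ of the same subspace, as one sees by taking $\psi=\z\cdot\bt$. So by Lemma \ref{Lflat} it has norm $\ls\eta+|\iota|$. Now \eqref{loc} and the coercivity of the nonradial part give
$$\eta\ge Q(\phi)\ge c-C(\eta^2+|\iota|).$$
Hence $\eta$ is bounded below when $M$ is large.

\emph{Step 3: weighted bounds.} Let the data have norm one in the second set of norms. Then $\|\phi\|+\|\mu\|\ls\e_1$. The equation for $w$ reads $-\Delta w=pU^{p-1}w+f$ with $\|f\|_{**}\ls1$. Here $f$ includes the multipliers of the conditions on $w$, which are bounded by testing with local bumps. Local estimates give $|w|\le C_RU$ for $r\le R$. Summing \eqref{3G} over the dyadic regions, we obtain
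$$\|w\|_*\le C\log j+C_R+CR^{-\tau}\|w\|_* .$$
Taking $R$ large finishes the proof.\qed

\subsection{Proof of Proposition \ref{Pres}}
Let $u$ be the solution for $h=0$ and $\alpha=0$. Let $Q_u$ be the Hessian of $J-\Lambda\cdot Cm-\mu\cdot\fa$ at $u$, extended to a Hermitian form. Since $u$ is a critical point of this function, $Q_u$ may be computed in any parametrization. Put $\Xi=\Theta_\z\circ\Phi$ and write
$$u\circ\Xi=v^{-a}(W+z),\qquad\na\Xi=vO(I+Z).$$
Let $\mathsf z_l$ be the supremum of $|z|+|\na z|+|Z|+|v'|$ over $|s-l|\le1$, $r\le2\log^2j$. By \eqref{sol}, Lemma \ref{LU}, \eqref{wall} and interior estimates, $\|\mathsf z\|_{\ell^2}\lx\e$. The forces $\sum_i\Lambda_ik_i(l)$ have $\ell^2$ norm $O(j^{-3/4})$ and $\ell^1$ norm $o(1)$.

\emph{Step 1: transplanting waves.} Let $\psi$ be a function on $\R^N\times\TT$ that decays exponentially in $x$. Denote by $|\psi|_2$ and $|\psi|_\infty$ the $\ell^2$ and $\ell^\infty$ norms, over the periods, of its exponentially weighted $H^1$ norms. Define the variation of $u$
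$$\psi^\sharp=\big(v^{1-n/2}\chi(r/\log^2j)\,\psi\big)\circ\Xi^{-1}.$$
As an element of $\cH$ it has norm $\ls|\psi|_2$. To compute $Q_u(\psi^\sharp,\phi_1)$, we represent $\psi^\sharp$ as a variation of $w$ alone and compare with \eqref{Q}. The coefficients differ from those of the straight string by $\lx\mathsf z_l$. Hence
\begin{equation}\label{tr}
\big|Q_u(\psi^\sharp,\phi_1)-Q^0((0,\psi),\phi_1^0)\big|\lx\e\,|\psi|_\infty\|\phi_1\|,
\end{equation}
where the components of $\phi_1^0$ are now multiplied by the appropriate powers of $v$.

Call $b$ \emph{twisted} if $b(s)e^{i\theta s}$ is $j$-periodic. Since $L\Psi=0$, the form $Q^0((0,\Psi),\cdot)$ vanishes on the fibre $\theta$. So it vanishes on every $w$ and on each coordinate $\xi_l$. Freezing $b$ on each period therefore gives $\|Q^0((0,b\Psi),\cdot)\|\ls\|b'\|_2$. Thus
\begin{equation}\label{F1}
\|Q_u((b\Psi)^\sharp,\cdot)\|_{\cH'}\lx\mathcal N(b):=\|b'\|_2+\e\|b\|_\infty .
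\end{equation}
The displacement of $(b\Psi)^\sharp$ oscillates like $e^{i\theta l}$. Summation by parts shows that a correction of norm $\lx\mathcal N(b)$ puts it in the kernel of $C$.

\emph{Step 2: the transport equation.} Up to the cut-off, the density of $J''(u)$ at $\psi^\sharp$ is
$$\Big(\big|(I+Z)^{-T}\big(\na\psi+(1-\tfrac n2)\tfrac{v'}v\psi e_n\big)\big|^2-p(W+z)^{p-1}|\psi|^2\Big)\det(I+Z).$$
Take $\psi=\Psi$, subtract the value at $z=Z=v'=0$, and integrate over $r\le\log^2j$. Call the result $B(s)$. It is real, and $\|B\|_2\lx\e$. For twisted $b$ and $b_1$, the equation $L\Psi=0$ gives
$$\langle L(b\Psi),b_1\Psi\rangle=-2i\mathsf f\int b'\bar b_1+O(\|b'\|_2\|b_1'\|_2).$$
Therefore
\begin{equation}\label{F2}
\Big|Q_u((b\Psi)^\sharp,(b_1\Psi)^\sharp)-\int(-2i\mathsf fb'+Bb)\bar b_1\Big|\lx\mathcal N(b)\mathcal N(b_1)+j^{-3/4}\|b\|_2\|b_1\|_\infty .
\end{equation}

\emph{Step 3: the phase.} We claim that, for a constant $c_1=c_1(W)$,
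\begin{equation}\label{F3}
\int_\TT B=2\mathsf f\,c_1P(\G)+o(1).
\end{equation}
The terms of $\int B$ that are quadratic in $(z,Z,v')$, or linear in $v'$, are $o(1)$.

Next let $\mathcal M=O(r^{2-2N})$ be any periodic $O(N)$-invariant tensor. Consider its pairing with $Z=Z_\Phi+v^{-1}O^T\na_{x,s}X$ over $r\le2d^{1/2}$. The first summand gives $O(\int|v'|)$. The second gives a bounded multiple of $\int\G''\cdot\z$, plus $o(1)$. By \eqref{EL}, $|\int\G''\cdot\z|\ls d^{1/2}\|\z\|=o(1)$. So all such terms linear in $Z$ are $o(1)$.

By (ii), $|\Psi|$ is even in $t$. So by (i) there is a radial, even, periodic solution of
$$LY=-p(p-1)W^{p-2}|\Psi|^2,\qquad Y=c_Y|x|^{2-N}+O(r^{2-N-\tau})\ \text{ at infinity}.$$
With $\chi_*=\chi(r/d^{1/2})$, we have shown that $\int B=\iint z\chi_*LY+o(1)$.

Test the equation for $u$ with $\chi_*Y$, multiplied by the power of $v$ that cancels the scaling factors. The forces and the terms linear in $Z$ and $v'$ give $o(1)$. The difference $z-(\hat W-W)$ comes from $U-\tilde U+w$, whose Dirichlet norm is $\lx\e$. With \eqref{wall}, the quadratic terms are therefore $\lx\e^2d^{(N-2)/2}\le j^{-1/4}$. Hence
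$$\iint z\chi_*LY=\iint z\,[\Delta,\chi_*]Y+o(1).$$
On the right we may replace $z$ by $\hat W-W$. By \eqref{hardy} the error is $\lx\e j^{1/2}d^{(2-N)/4}\le d^{-1/4}$. We then freeze the parameters on each period, and use the same identity backwards for $W_D-W$. This gives
$$\int B=\int_\TT\Big(\int_\cC(W_{D(s)}-W)\,LY\Big)ds+o(1).$$
Finally, extend $W_D$ by zero and move $L$ onto $W_D-W$. The term $\la_DZ_1$ is odd and drops out. The nonlinear remainder contributes $O(\int W^{p-1}(W_D-W)^2)=O(D^{2-N-\tau})$. By \eqref{flux}, the wall contributes $c'D^{2-N}+O(D^{2-N-\tau})$. Since $\int D^{2-N-\tau}\ls d^{1-\tau}\to0$, \eqref{F3} follows from \eqref{V}.

By \eqref{F3} and \eqref{nr}, the operator $-2i\mathsf f\pa_s+B$ is invertible on twisted functions. Its inverse is uniformly bounded from $L^1$ to $L^\infty$.

\emph{Step 4: conclusion.} Suppose that the proposition fails. By Lemma \ref{Lsol} there is a unit vector $\alpha$, with frequencies near $+\theta$, such that $\|H\alpha\|\ls j^{-5}$. Write $\alpha_l=b(l)e^{i\theta l}$, where $b$ is twisted, has frequencies at most $\ka_0$, and $\|b\|_2=1$. Let $\phi_\alpha$ be the derivative of the solution of \eqref{con} in the direction $\alpha$. Then
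\begin{equation}\label{null}
Q_u(\phi_\alpha,\phi_1)=\langle H\alpha,\fa'\phi_1\rangle\qquad\text{whenever }C\z_1=0 .
\end{equation}

For the straight string the corresponding problem is solved fibre by fibre, by a function $\psi_\alpha$ and a Fourier multiplier $H^0(\ka)$. The fibre solutions decay exponentially, are smooth in $\ka$, and equal $\Psi$ at $\theta$. So $|\psi_\alpha-b\Psi|_2\ls\|b'\|_2$. Also $H^0(\theta)=0$ and $(H^0)'(\theta)=2\mathsf f\ne0$, so $\|H^0\alpha\|\simeq\|b'\|_2$.

By \eqref{tr} and $|v-1|\le\e$, the pair $(\psi_\alpha^\sharp,H^0\alpha)$ solves the linearization of \eqref{con} with an error $\lx\e$. Proposition \ref{Plin} gives $\|\phi_\alpha-\psi_\alpha^\sharp\|+\|(H-H^0)\alpha\|\lx\e$. Consequently
$$\mathcal N(b)+\|\phi_\alpha-(b\Psi)^\sharp\|\lx\e .$$

Now solve $-2i\mathsf fb_1'+Bb_1=b$. Then $\|b_1\|_\infty\ls j^{1/2}$ and $\mathcal N(b_1)\lx d$. Use the corrected $(b_1\Psi)^\sharp$ as a test function in \eqref{null}. By \eqref{F1} and \eqref{F2},
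$$1=\int(-2i\mathsf fb'+Bb)\bar b_1\lx j^{-4}+\e d+j^{-1/4}.$$
Since $\e d\le j^{-1/6}$, this is a contradiction.\qed

\section{Appendix: proof of Proposition \ref{Pstr}}

Apart from $N,a,\s,W,L$, the notation of this section is local. By scaling, any period is allowed. The function $S=x\cdot\na_xW+aW$ satisfies $LS=2W_{tt}$. Let $L_\ka=L-2i\ka\pa_t+\ka^2$, acting on radial periodic functions, and let $f_\ka=S+W_t/(i\ka)$. Since $\int(W_t+2S_t)W_t=-(1-\s)\|W_t\|^2$, we have
\begin{equation}\label{id}
\begin{aligned}
L_\ka W_t&=\ka^2W_t-2i\ka W_{tt},&\langle L_\ka f_\ka,W_t\rangle&=i\ka(1-\s)\|W_t\|^2,\\
L_\ka f_\ka&=\ka^2S-i\ka(W_t+2S_t),&\langle L_\ka f_\ka,f_\ka\rangle&=\ka^2\|S\|^2-(1-\s)\|W_t\|^2 .
\end{aligned}
\end{equation}

In both cases below, $L_\ka$ converges to a limit operator which has a kernel only for $\ka=0$, modulo the dual lattice. So waves occur only for small $\ka$. On odd functions the limit operator is nonnegative, with an isolated simple zero eigenvalue. So $W_t$ is the ground state among odd functions, and has one sign on a half period.

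Let $R_\ka$ invert the form of $L_\ka$ on a fixed complement of the limit kernel. Waves correspond to null vectors of the Schur complement
$$\mathsf M(f,g)=\langle L_\ka f,g\rangle-\langle R_\ka L_\ka f,L_\ka g\rangle ,$$
which extends holomorphically to small $\ka$ with $|\arg\ka|<\pi/8$. Suppose that there
\begin{equation}\label{det}
\det\mathsf M=c\,\ka^2\big(\ka^2-\ka_*^2+o(|\ka|^2+\ka_*^2)\big),\qquad c\ne0,\quad0<\ka_*\to0 .
\end{equation}
By Rouch\'e's theorem, $\det\mathsf M$ then has exactly one small positive zero, and it is simple. So the kernel at that point is one-dimensional, and the $\ka$-derivative of the form on it is not zero. This derivative is a multiple of the flux. Thus \eqref{det} implies (ii).

\subsection{Exponents close to $p_1$}
Let $B$ be the standard bubble in $\R^N$. On radial functions, $-\Delta-p_1B^{p_1-1}$ has exactly one negative eigenvalue, with eigenfunction $Z_0>0$, and its kernel is spanned by $Z=x\cdot\na B+\frac{N-2}2B$ \cite{BE}. Scale $B$ so that this eigenvalue is $-1$, and work with period $2\pi$. The limit kernel is spanned by $Z$, $Z_0\cos t$ and $Z_0\sin t$.

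The map $(W,p)\mapsto W-(-\Delta)^{-1}W^p$ is smooth near $(B,p_1)$ on even radial functions, for the norm $\sup|W|/B$. Write $W=B_\mu+sZ_{0,\mu}\cos t+\phi$, where $\mu$ is a dilation parameter, and eliminate $\phi$. Two equations $b_1=b_2=0$ remain, the projections on $Z_\mu$ and on $Z_{0,\mu}\cos t$. The first is even in $s$ and the second is odd.

At $s=0$ and $p=p_1$ we have $b_1=0$ for all $\mu$, while $b_2/s$ is a nonzero multiple of $\mu^2-1$. Moreover $\pa_pb_1$ is a nonzero multiple of
$$\int B^{p_1}Z\log B=\frac{N-2}{2(p_1+1)}\int B^{p_1+1}.$$
The implicit function theorem gives solutions $W=B+sZ_0\cos t+O(s^2B)$, with exponents $p(s)$. By \eqref{poh}, $\s\simeq s^2$. So $p(s)$ covers an interval $(p_1-\e_n,p_1)$.

Put $f_1=W_t/s$, $f_2=W_{tt}/s$, $f_3=f_\ka$ and $\nu=s+|\ka|$. Since $N\ge7$, $rS$ is bounded in $L^2$. Also $Lf_2=p(p-1)W^{p-2}W_t^2/s=O(s)$. So \eqref{id} gives
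$$\mathsf M_{11}=O(\ka^2),\quad\mathsf M_{12}=-2i\ka\|f_2\|^2+O(\ka\nu),\quad\mathsf M_{22}=O(\nu),\quad\mathsf M_{31},\mathsf M_{32}=O(\ka\nu),$$
and $\mathsf M_{33}=\langle L_\ka f_\ka,f_\ka\rangle+O(\nu^4)$. Hence
$$\det\mathsf M=-4\ka^2\|f_2\|^4\big(\ka^2\|S\|^2-(1-\s)s^2\|f_1\|^2+O(\nu^3)\big),$$
which is \eqref{det}. At $\ka=0$, on even functions, use the basis $(f_2,S)$. The diagonal entries are $O(s)$ and $O(s^2)$, and the off-diagonal entry is $2s\|f_2\|^2+O(s^2)$. This proves (i).

\subsection{High dimensions}
Since $p=1+4/(N-2+\s)$, it is enough to treat any sequence with $N\to\infty$ and $\s\to\s_\infty\in(0,1)$. Put $a_0=\frac{N-2}2$, $h=\sqrt a/a_0\to0$, and
$$W=a_0^a\,|x|^{-a_0}v(\xi,\eta),\qquad|x|=e^{h\xi},\quad t=h\eta .$$
The equation becomes
\begin{equation}\label{v}
-v_{\xi\xi}-e^{2h\xi}v_{\eta\eta}=av\big[(e^{\s h\xi}v^2)^{1/a}-1\big].
\end{equation}
Its limit is $-\Delta v=v\log v^2$. This has the solutions $v_0=G(\xi)P(\eta)$, where $G=e^{(1-\xi^2)/2}$ and $-P''=P\log P^2$.

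\emph{Step 1: the limit profiles.} For $m>0$, let $P$ be the positive periodic solution with maximum at $0$ and $P'^2+P^2(\log P^2-1)=-e^{-m}$. Let $\Lambda$ be its period and $K=\int_0^\Lambda P'^2$. Dots denote derivatives in $m$. With $z=-m-\log P^2$ and $\phi(z)=e^z-z-1$, we have
$$\Lambda=\int_{\phi<m}(m-\phi)^{-1/2}dz,\quad K=\int_{\phi<m}e^{-m-z}(m-\phi)^{1/2}dz,\quad\dot K=\tfrac12e^{-m}\Lambda,\quad\int_0^\Lambda P^2=2(K+\dot K).$$
The logarithm of the integrand of $K$ is uniformly concave in $(m,z)$ for bounded $m$. Marginals of log-concave functions are log-concave \cite{Pr}. Applying this after multiplication by $e^{cm^2}$, we get $K\ddot K<\dot K^2$.

The Laplace transform of $\Lambda$ is
$$\sqrt{\pi/\beta}\,e^\beta\beta^{-\beta}\Gamma(\beta)=\sqrt2\,\pi\beta^{-1}e^{\mu(\beta)}.$$
By Binet's formula, $\mu$ is the Laplace transform of the positive function $\frac1m(\frac12-\frac1m+\frac1{e^m-1})$. So $\dot\Lambda$, whose transform is $\sqrt2\,\pi(e^\mu-1)$, is positive.

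The ratio $2\int P'^2/\int P^2=K/(K+\dot K)$ thus has positive derivative. It runs from $0$ to $1$, since $\dot K\to0$ as $m\to\infty$. Fix $m$ so that it equals $\s_\infty$.

The linearization at $v_0$ is $(-\pa_\xi^2+\xi^2-3)+\mathsf H$, where $\mathsf H=-\pa_\eta^2-\log P^2\ge0$. The first summand has eigenvalues $-2,0,2,\dots$. We have $\mathsf HP=0$ and $\mathsf HP'=2P'$. So these two Hill equations have only the Floquet multiplier $1$. Neither has a second periodic solution, since $P>0$ and $\dot\Lambda\ne0$. The limit kernel is therefore spanned by $G'P$ and $GP'$.

\emph{Step 2: existence.} Choose $\bar v=K_0e^{-|\xi|}>v_0$. Let $g_N$ be the right side of \eqref{v}, with $v^2$ replaced by $\min(v^2,\bar v^2)$ inside the bracket. Then
\begin{equation}\label{conf}
\pa_vg_N\le C-c\min(|\xi|,N).
\end{equation}
Fix $R$ and $C_0$ with $C_0\mathbf 1_{|\xi|<R}-\pa_vg_N\ge1$. Fix an odd $\varphi\in C_c^\infty(-R,R)$ with $\int\varphi G'\ne0$. We work with functions that are even and $\Lambda$-periodic in $\eta$. Given $f\in L^2(|\xi|<R)$, $\la\in\R$ and $k$ near $1$, the equation
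$$-v_{\xi\xi}-k^2e^{2h\xi}v_{\eta\eta}-g_N+C_0\mathbf 1_{|\xi|<R}(v-f)=\la\varphi$$
is solved by the minimizer $v$ of a uniformly convex functional. We impose
\begin{equation}\label{sys}
f=v|_{|\xi|<R},\qquad\int v\varphi=0,\qquad k^2\int e^{2h\xi}v_\eta^2=\frac\s{2a+2}\int v(g_N+av).
\end{equation}
This system is a compact perturbation of the identity in $(f,\la,k)$.

As $N\to\infty$ the minima and the minimizers converge, also for weakly convergent data. This follows from lower semicontinuity and comparison with compactly supported functions. Then each nonnegative term of the energy converges. So \eqref{sys} converges, uniformly on bounded sets, to a limit system whose last equation is $2k^2\int v_\eta^2=\s_\infty\int v^2$.

The limit system has the solution $(v_0,0,1)$, and it is differentiable there. Indeed, by uniform convexity the difference quotients of $v$ are bounded in $H^1$, and their limits solve the linearized equation. The derivative is invertible. Testing with $G'P$ removes the variation of $\la$. The constraint and Step 1 show that the remaining variation is tangent to the family $GP$. Along that family the last equation has nonzero derivative.

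The Leray--Schauder degree now gives solutions of \eqref{sys} with $v\to v_0$ locally uniformly. The maximum principle in $|\xi|>R$ gives $0<v\le\bar v$, so the truncation is inactive. Multiply the equation by $v_\xi$. By the last equation of \eqref{sys} we get $\la\int\varphi v_\xi=0$, so $\la=0$. After rescaling $\eta$ by $k$, we have a solution of \eqref{v}.

The corresponding $W$ has finite energy. Moreover $W^{p-1}$ is $O(|x|^{-2+c})$ near the axis and $O(|x|^{-2-c})$ at infinity, for some $c>0$ depending on $N$. So $W$ is a weak solution across the axis. Iterating $W=(-\Delta)^{-1}W^p$ gives $W\le Cr^{2-N}$.

\emph{Step 3: the waves.} By \eqref{conf}, the linearizations of \eqref{v} converge in the norm resolvent sense. Testing the equations for $v$ and $v_\eta$ with exponential weights shows that $v$, $\na v$ and $\na v_\eta$ are bounded in $L^2(e^{|\xi|})$. So we may pass to the limit in the Schur complement.

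Let $\ka$ now be conjugate to $\eta$. Up to factors, $W_t$, $S$ and $f_\ka$ correspond to
$$f_1=v_\eta,\qquad f_2=v_\xi+\tfrac{\s h}2v,\qquad f_3=f_2+\frac{hf_1}{i\ka}.$$
Let $R_0$ be the limit of $R_\ka$, and put
$$m_0=(1-\s_\infty)K\|G\|^2,\quad m_1=4\langle R_0GP'',GP''\rangle-\|GP'\|^2,\quad m_2=\|G'P\|^2-4\langle R_0G'P',G'P'\rangle .$$
Then \eqref{id} gives
$$\mathsf M_{11}=-\ka^2(m_1+o(1)),\quad\mathsf M_{31}=i\ka h(m_0+o(1))+o(\ka^2),\quad\mathsf M_{33}=m_2\ka^2-m_0h^2+o(|\ka|^2+h^2).$$
Hence
$$\det\mathsf M=-\ka^2\big(m_1m_2\ka^2-m_0(m_1-m_0)h^2+o(|\ka|^2+h^2)\big).$$
At $\ka=0$, on even functions, $\mathsf M(f_2,f_2)=h^2(m_0-m_1+o(1))$. So (i) and \eqref{det} hold, provided that $m_2>0$ and $m_1>m_0$.

The equation $\mathsf H(P\psi)=2P'$ has the periodic solution given by $\psi'=-1+\Lambda P^{-2}/\int P^{-2}$. This yields $m_2=\|G'\|^2\Lambda^2/\int P^{-2}>0$.

The periodic function $\psi_1=\Lambda\pa_\Lambda P+\eta P'$ solves $(\mathsf H-2)\psi_1=-2P''$, and $2\int P'\psi_1'=K+\Lambda\,dK/d\Lambda$. This yields $m_1=\|G\|^2\Lambda\dot K/\dot\Lambda$. By Step 1,
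$$0<\frac{\dot\Lambda}\Lambda=1+\frac{\ddot K}{\dot K}<1+\frac{\dot K}K .$$
Therefore $m_1>\|G\|^2K\dot K/(K+\dot K)=m_0$. This proves Proposition \ref{Pstr}, and with it Theorems \ref{T1} and \ref{T2}.\qed

\end{document}
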